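\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumitem,geometry,hyperref}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\dlog}{d\log}
\newcommand{\ord}{\operatorname{ord}}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem*{coro}{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Varieties with a lifting of Frobenius in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

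\begin{abstract}
Achinger, Witaszek and Zdanowicz conjectured that a smooth projective variety which lifts modulo $p^2$ together with its Frobenius is, up to a finite étale cover, a toric fibration over an abelian variety. We prove this in every dimension when $p$ is large compared with the dimension and the degree, and for every $p$ when the Picard number is one.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. A smooth variety $X$ over $k$ is \emph{$F$-liftable} if it has a flat lifting over $W_2(k)$ to which the absolute Frobenius $F$ extends. The basic examples are toric varieties and ordinary abelian varieties. They can be combined: a \emph{toric fibration} over an abelian variety $A$ is a bundle $\cP\times^S V\to A$, where $S$ is a torus, $\cP\to A$ an $S$-torsor and $V$ a toric variety for $S$. One expects that there is essentially nothing else.

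\begin{conj}[\cite{AWZ1}]
A smooth projective $F$-liftable variety has a finite étale Galois cover whose Albanese morphism is a toric fibration. In particular, it is toric if it is simply connected.
\end{conj}

Mehta and Srinivas \cite{MS} treated varieties with torsion canonical class, and \cite{BTLM} showed that $F$-liftability implies Bott vanishing. The conjecture was proved for homogeneous spaces in \cite{AWZ1}, and for surfaces and the Fano threefolds of the Mori--Mukai list in \cite{AWZ2}. Liftings on $\PP^n$ compatible with a divisor are studied in \cite{KSW}. For the parallel questions about endomorphisms, see \cite{KT,LM,MY}. In higher dimension, these works on the conjecture start from a special class of varieties. Here we prove:

\begin{mthm}
Let $X\subset\PP^N$ be a smooth projective $F$-liftable variety of dimension $n$ and degree $\delta$.
\begin{enumerate}[label=(\roman*)]
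\item There is a number $p_0(n,\delta)$ such that the conjecture holds for $X$ if $p\geq p_0(n,\delta)$.
\item If $X$ contains a very free rational curve of degree $b$ and $p>b^n$, then $X$ is toric.
\item If $X$ has Picard number one, the conjecture holds for $X$ for every $p$: either $X\simeq\PP^n$, or $X$ is an étale quotient of an abelian variety.
\end{enumerate}
\end{mthm}

Thus the conjecture holds for all but finitely many primes in every bounded family. We do not prove it for the remaining primes when the Picard number is at least two. The restriction is harmless for varieties coming from characteristic zero:

\begin{coro}
Let $X$ be a simply connected complex projective manifold. Suppose that, for some model of $X$ over a finitely generated ring, the geometric fibres over a Zariski dense set of closed points are $F$-liftable. Then $X$ is toric.
\end{coro}

The difficulty is that the structures provided by a lifting are single-valued only in the étale topology. Guenancia \cite{G} met a similar obstacle with Kähler--Einstein metrics along a self-intersecting divisor. He separates the branches on an étale neighbourhood, completes it to a \emph{finite} normal cover, and applies a global theorem on that cover. A similar device appears twice here: for the branches of a family of rational curves, and for an étale slice in the space of Frobenius splittings of $\PP^m$. In both cases the finite cover turns out to be unramified. There are four steps:

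\begin{enumerate}[label=\textit{Step \arabic*.},leftmargin=*]
\item Separate the branches of a family of minimal rational curves on a finite cover, and show that the cover is étale.
\item Show that these curves are the lines of a $\PP^m$-bundle on a dense open set.
\item Show that the degenerate fibres are linear, and use a second finite cover to produce an action of $\Gm$ on $X$.
\item Apply induction to a divisor fixed by this action.
\end{enumerate}

Several ingredients are borrowed. The use of fixed forms along rational curves comes from \cite{AWZ1}. Step 2 adapts arguments of Mori \cite{Mo}, Kebekus \cite{Ke} and Araujo \cite{Ar}. The use of invariant theory to split a projective bundle goes back to Amerik \cite{Am}, and the slice is Luna's \cite{Lu}. The last section gives an example showing where the size of $p$ matters.

\section{Frobenius liftings vs Cartier splittings}

Consider first a lifting of Frobenius in local coordinates, $\tilde F^*y_j=y_j^p+pg_j$. The operator $\xi=\tilde F^*/p$ on $1$-forms is defined modulo $p$, and $\xi(dy_j)=y_j^{p-1}dy_j+dg_j$. For the standard lifting on a torus all $g_j$ vanish, and $\xi$ fixes the forms $\dlog y_j$. This operator is all that we shall use.

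\begin{defi}
Let $X$ be smooth over a base of characteristic $p$. A \emph{Cartier splitting} is an additive endomorphism $\xi$ of the sheaf of relative $1$-forms such that $\xi(\varphi\alpha)=\varphi^p\xi(\alpha)$ and $\xi(d\varphi)-\varphi^{p-1}d\varphi$ is locally exact, for all local functions $\varphi$ and forms $\alpha$.
\end{defi}

The definition applies to function fields too. It is stable under base change and étale pull-back. Over $k$, the second condition says that $\xi(\alpha)$ is closed and $C\xi(\alpha)=\alpha$, where $C$ is the Cartier operator. We write $\det\xi$ for the determinant of the linear map $F^*\Omega\to\Omega$ defined by $\xi$.

In étale coordinates $y_1,\dots,y_m$, the form $\bigwedge\xi(dy_j)=h\,dy_1\wedge\dots\wedge dy_m$ differs from $\bigwedge y_j^{p-1}dy_j$ by an exact form. Hence
\begin{equation}\label{det}
(\partial_1\cdots\partial_m)^{p-1}h=(-1)^m .
\end{equation}
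So $\det\xi\neq0$, and it defines a splitting of Frobenius. Moreover, a Cartier splitting of a function field over $k$ satisfies
\begin{equation}\label{ord}
\ord_w(\det\xi)\leq p-1
\end{equation}
for every divisorial valuation $w$, the order being computed in a basis of $\Omega_w:=\Omega_{\OO_w/k}$. Indeed, if $t$ is a uniformizer, derivations of $\OO_w$ preserve $t^p\OO_w$.

From now on $X$ is smooth, projective and connected over $k$, with a Cartier splitting $\xi$. We put
\[\Gamma=\operatorname{div}(\det\xi)\in|(1-p)K_X|,\qquad U=X\smallsetminus\Gamma .\]
Let $\cB=F_*\OO_X/\OO_X$ be the sheaf of locally exact $1$-forms. As Frobenius splits, it is bijective on $H^i(X,\OO_X)$. Therefore $H^i(X,\cB)=0$ for all $i$.

We shall use the following standard consequences of Lang's theorem. The fixed sections of a $p$-linear endomorphism of a vector bundle $E$ form an étale sheaf of $\mathbb F_p$-vector spaces. If the associated map $F^*E\to E$ is invertible, this sheaf is a local system $\mathbb L$ and $E=\mathbb L\otimes\OO$. Over a separably closed field $\kappa$, every stable subspace of $E\otimes\kappa'$ is then spanned by fixed vectors of $E$, for any field extension $\kappa'/\kappa$. From now on, $\mathbb L$ denotes the local system of fixed $1$-forms on $U$.

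\begin{defi}
A divisorial valuation $w$ of $k(X)$ is \emph{logarithmic} if $\xi$ preserves $\Omega_w(\log):=\Omega_w+\OO_w\dlog t$, where $t$ is a uniformizer. A prime divisor is logarithmic if its valuation is.
\end{defi}

\begin{lemm}\label{log}
\begin{enumerate}[label=\alph*.]
\item If $w$ is logarithmic, then $\xi$ preserves $\Omega_w$, the order in \eqref{ord} equals $p-1$, and $\mathbb L$ is unramified at $w$.
\item For every prime divisor $D\subset X$ there is a unique exact rational form $\beta_D$ such that $\xi(\dlog t)-\dlog t-\beta_D$ is regular wherever $t$ is a local equation of $D$. It is regular off $D$. If it vanishes, then $D$ is logarithmic.
\end{enumerate}
\end{lemm}

\begin{proof}
$a.$ An exact form in $\Omega_w(\log)$ is regular, because $C$ takes the $p$-th root of the residue. Applied to $\xi(d\varphi)-\varphi^{p-1}d\varphi$, this gives the first claim. In a basis of $\Omega_w(\log)$, the order of $\det\xi$ is nonnegative, and it is $p-1$ less than in a basis of $\Omega_w$. By \eqref{ord} it is zero, which gives the other claims.

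$b.$ The form $\xi(\dlog t)-\dlog t$ is exact and regular off $D$. It changes by a section of $\cB$ when $t$ is multiplied by a unit. Now use $H^0(X,\cB)=H^1(X,\cB)=0$.
\end{proof}

A morphism $u:\PP^1\to X$ is \emph{free} if $u^*T_X$ is globally generated. We allow constant maps.

\begin{lemm}\label{free}
There is an open set $U^+\supset U$, containing the generic point of every non-logarithmic prime divisor, such that every morphism $\PP^1\to X$ whose image meets $U^+$ is free.
\end{lemm}

\begin{proof}
Suppose $u$ is not free. Let $E\subset u^*\Omega_X$ be the sum of the summands of highest degree $\mu>0$. Taking the $(p-1)$-jet of $\xi(\alpha)$ defines a linear map from $F^*\Omega_X$ to the bundle of $(p-1)$-jets of $1$-forms. That bundle has graded pieces $\operatorname{Sym}^j\Omega_X\otimes\Omega_X$ for $0\leq j\leq p-1$. On $\PP^1$, their summands have degree at most $(j+1)\mu$, whereas those of $F^*E$ have degree $p\mu$. So $F^*E$ maps into $\operatorname{Sym}^{p-1}E\otimes E$.

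In other words, if $y=u(z)$ and $\alpha$ is a local form with $\alpha(y)\in E_z$, then $\xi(\alpha)$ vanishes to order at least $p-1$ at $y$, with term of degree $p-1$ in $\operatorname{Sym}^{p-1}E_z\otimes E_z$. Expanding the determinant along a column, we see that $\det\xi$ vanishes to order at least $p-1$ at $y$, with term of degree $p-1$ in $\operatorname{Sym}^{p-1}E_z$. In particular $y\notin U$.

Suppose that $y$ is a smooth point of $\Gamma_{\rm red}$, on the component $D=(t=0)$. By \eqref{ord}, $\det\xi$ is $t^{p-1}$ times a unit, so $dt\in E_z$. Thus $\xi(dt)$ vanishes to order at least $p-1$ at $y$. If such points are dense in $D$, then $\xi(\dlog t)=\alpha/t$ with $\alpha$ regular. This form is closed, so $dt\wedge\alpha=t\,d\alpha$, and the pole is logarithmic. Hence $D$ is logarithmic. We can therefore add to $U$ a dense open subset of each non-logarithmic component of $\Gamma$.
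\end{proof}

\section{Minimal rational curves}

\subsection{Previous results}
Free morphisms form a smooth open subscheme of $\operatorname{Hom}(\PP^1,X)$, on which evaluation at a point is smooth. The general member of a component avoids any given subset of codimension two \cite[II.3.5, II.3.7]{Ko}. A finite normal cover of $X$ which is unramified in codimension one is étale, and the étale fundamental group is a birational invariant of smooth projective varieties \cite[X.3]{SGA1}. We also need:

\begin{theo}[\cite{MS}]\label{MS}
A Frobenius split smooth projective variety with trivial tangent bundle has a finite étale cover by an abelian variety.
\end{theo}

Fix an ample divisor $H$, and assume in this section that $X$ has a nonconstant free morphism. Let $d$ be the least $H$-degree of such a morphism, and let $\cM$ be a component of the scheme of free morphisms of degree $d$. Its members are birational onto their images. Let $\cK=\cM/\operatorname{Aut}(\PP^1,0)$ be the variety of pointed curves. Evaluation at $0$ is a smooth morphism $\cK\to X$, with fibres $\cK_x$ of dimension $a-2$, where $a$ is the anticanonical degree of the curves.

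This morphism is proper over $U^+$. Indeed, a limit cycle through a point of $U^+$ has a free component by Lemma \ref{free}, so it is integral by minimality of $d$. Bend and break then gives $a\leq n+1$ \cite[II.2.14, IV.2.6]{Ko}. On a connected étale cover of $X$ we use the pull-backs of $H$ and $\xi$, which leaves $d$ unchanged.

\subsection{Separating the branches}

\begin{prop}\label{sep}
After replacing $X$ by a connected finite étale cover and $\cM$ by a lift, there is a $\xi$-stable subbundle $\cN\subset\Omega_U$ such that
\[H^0(\PP^1,u^*\Omega_X)=\cN_x\subset\Omega_{X,x}\]
whenever $u\in\cM$ and $x=u(0)\in U$.
\end{prop}

\begin{proof}
Let $u(0)=x\in U$. As $u$ is free, $H^0(u^*\Omega_X)$ injects into $\Omega_{X,x}$. It is $\xi$-stable, so it is spanned by its fixed vectors. Fixed sections are sections of an étale sheaf, and by proper base change they extend over an étale neighbourhood of $u$ in $\cM$. So $h^0(u^*\Omega_X)$ is lower semicontinuous in $u$. Being upper semicontinuous too, it is a constant $r$.

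We obtain a morphism from $\cK|_U$ to the finite étale $U$-scheme of $r$-dimensional subspaces of $\mathbb L$. Let $U'$ be its image, a connected component, and let $X'$ be the normalization of $X$ in $U'$. By Lemma \ref{log}, $X'\to X$ is unramified over logarithmic divisors. The Stein factorization of the smooth proper morphism $\cK|_{U^+}\to U^+$ is a connected étale cover of $U^+$ which dominates $U'$. So $X'\to X$ is unramified over all other divisors as well, and it is étale. Lift each pointed curve through the point of $U'$ that it defines, and take for $\cN$ the tautological subbundle.
\end{proof}

Put $m=n-r$. For $u\in\cM$ meeting $U$, the bundle $u^*T_X$ is the sum of $\OO^r$ and an ample bundle of rank $m$ and degree $a$. The ample part receives a nonzero map from $T_{\PP^1}$, so $a\geq m+1$.

\subsection{Leaves}
A \emph{leaf} is an unramified morphism $g:\PP^m\to X$ with trivial normal bundle, which meets $U$ and whose restrictions to lines belong to $\cM$. A leaf is the normalization of its image. Indeed, an unramified surjection onto a normal variety is étale, and $\PP^m$ has no nontrivial étale quotient since $\chi(\OO_{\PP^m})=1$.

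For $x\in U$, let $W_x\to\cK_x$ be the universal $\PP^1$-bundle, and let $\sigma_0$ be the section contracted to $x$. Its normal bundle $N_0$ has negative degree on every curve in $\cK_x$, by the Hodge index theorem. If all members of $\cK_x$ are immersive at $0$, their tangent directions define a morphism
\[\tau:\cK_x\longrightarrow\PP(\cN_x^\perp)=\PP^{m-1},\qquad\tau^*\OO(-1)=N_0,\]
which is therefore finite.

\begin{lemm}\label{leaves}
\begin{enumerate}[label=\alph*.]
\item If $p\nmid d$, then $a=m+1$.
\item If $a=m+1$ and $x\in U$, each component of $\cK_x$ is the family of lines through a point in a leaf.
\end{enumerate}
\end{lemm}

\begin{proof}
$a.$ Suppose $a\geq m+2$. Then $\tau$ cannot be finite. So the closed set of pointed curves with $du(0)=0$ has a component $\mathcal C\subset\cK$ dominating $X$. Take a general $c\in\mathcal C$, with image $x\in U$. The fibre of $\mathcal C$ over $x$ has dimension $\dim\mathcal C-n$. The fibre over $x$ of the universal curve on $\mathcal C$ has dimension at least $\dim\mathcal C+1-n$ at the marked point of $c$. Exchanging the two marked points, we find a complete curve in $W_x$ which consists of non-immersive points, meets $\sigma_0$, and is not contained in $\sigma_0$. It is not a fibre of $W_x$.

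Pull $W_x$ back to the normalization of this curve. We get a ruled surface with two distinct sections $\sigma_0,\sigma_1$ which meet, such that $\sigma_0^2<0$ and the fibres map to $X$ with zero derivative along $\sigma_1$. Choose locally a fibre coordinate $t$ vanishing on $\sigma_1$, and identify the pull-back of $H$ with $\OO(d)$. The logarithmic derivative at $t=0$ of the section $(1-\eta t)^d$, computed in a frame of $H$ on $X$, does not depend on the frame. It equals $c_0-d\cdot\eta$ for a regular function $c_0$ on the base. As $p\nmid d$, it vanishes for a unique $\eta$. The points $t=1/\eta$ form a section $\sigma_2$ disjoint from $\sigma_1$, so $\sigma_2^2=-\sigma_1^2$. Every section other than $\sigma_0$ has positive self-intersection. Hence $\sigma_2=\sigma_0$, which contradicts the fact that $\sigma_0$ meets $\sigma_1$.

$b.$ Now $u^*T_X=\OO(2)\oplus\OO(1)^{m-1}\oplus\OO^r$ for every $u\in\cK_x$. So $u$ is an immersion, with normal bundle $N_u=\OO(1)^{m-1}\oplus\OO^r$. The differential of $\tau$ is evaluation at $0$ on $H^0(N_u(-1))$, which is injective. Thus $\tau$ is étale, and it maps each component isomorphically onto $\PP^{m-1}$.

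Over that component $N_0=\OO(-1)$, so $W_x$ is the blow-up of a point $o\in\PP^m$. It induces a morphism $g:\PP^m\to X$. This is unramified at $o$ because the lines through $o$ are immersed. It is unramified elsewhere because $H^0(N_u(-1))$ injects into every fibre of $N_u(-1)$. The normal bundle of $g$ is trivial on each line through $o$. Its pull-back to the blow-up therefore comes from $\PP^{m-1}$, and restriction to $\sigma_0$ shows that it is trivial. All lines are then free, so they belong to $\cM$.
\end{proof}

\begin{proof}[Proof of the Main Theorem, (iii)]
If $\Gamma=0$, an étale cover trivializes $\mathbb L$, and Theorem \ref{MS} applies. Otherwise $X$ is Fano. It is then uniruled \cite{Mo}, so it has nonconstant free morphisms by Lemma \ref{free}. Kodaira vanishing holds on Frobenius split varieties. So $X$ and its connected étale covers have $\chi(\OO)=1$, and $X$ is simply connected. Likewise a torsion line bundle has $h^0=\chi=1$, so it is trivial.

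Extend $\cN$ to a saturated subsheaf of $\Omega_X$. It is trivial on a general member of $\cM$, so $\det\cN$ is numerically trivial. The nonzero section $\det(\xi|_{\cN})$ of $(\det\cN)^{1-p}$ therefore has no zeros. Off a subset of codimension two, the fixed sections of $\cN$ form a local system of rank $r$, which is trivial by purity. If $r>0$, we get a nonzero global closed form fixed by $C$. Such forms correspond to $p$-torsion line bundles \cite[III.4.14]{Mi}, a contradiction.

Hence $m=n$ and $a=n+1$. Lemma \ref{leaves}.$b$ gives a leaf $\PP^n\to X$, which is an isomorphism.
\end{proof}

\begin{prop}\label{bundle}
Suppose that $H$ is the pull-back of a hyperplane by an unramified morphism $\iota:X\to\PP^N$, and that $p>d^n$. After a finite étale cover, there are an open set $X_0\supset U$ and a smooth proper morphism $\pi:X_0\to T_0$ onto a smooth variety, with fibres $\PP^m$ and $m\geq1$.
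\end{prop}

\begin{proof}
Apply Proposition \ref{sep} and Lemma \ref{leaves}. If $m=n$, then $X=\PP^n$ and we are done. So assume $m<n$.

We claim that $\cK_x$ is connected for $x\in U$. The number of its components does not depend on $x$. We may therefore take $x=g_1(o)$, where $g_1$ is a leaf and $Y=\iota g_1(\PP^m)$ is smooth at $\iota(x)$. Let $g_2$ be any leaf with $g_2(o)=x$.

In $\widehat\OO_{X,x}$, the bundle $\cN$ has a basis of fixed forms. They can be written $\dlog\varphi_i$ with $\varphi_i(x)=1$, again by \cite[III.4.14]{Mi}. They pull back to zero on both leaves, so $\varphi_i-1$ vanishes to order at least $p$ on both. Thus the ideals of the two germs agree modulo $\mathfrak m_x^p$: each agrees with the ideal of the smooth $m$-dimensional germ $(\varphi_i=1)$.

The variety $Y$ has degree at most $d^m$, so it is cut out set-theoretically by forms of degree at most $d^m$. The pull-back of such a form by $\iota g_2$ has degree at most $d^{m+1}<p$ and vanishes to order at least $p$ at $o$. It is therefore zero. So $\iota g_2$ maps onto $Y$. Since $Y$ is smooth at $\iota(x)$ and $\iota$ is unramified, the two germs coincide. Hence $g_1$ and $g_2$ are isomorphic as pointed maps, and the claim follows.

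Leaves form a smooth open subscheme of $\operatorname{Hom}(\PP^m,X)$, because $H^1(g^*T_X)=0$. The group $\mathrm{PGL}_{m+1}$ acts freely on it. Let $T_0$ be the quotient algebraic space and $X_0\to T_0$ the universal $\PP^m$-bundle. The space $T_0$ is separated, since a family of leaves over a discrete valuation ring is the normalization of the closure of its generic image. The map $X_0\to X$ is étale because the normal bundles are trivial, and it is bijective over $U$ by the claim. By Zariski's Main Theorem it is an open immersion. So the leaves are embedded, and $T_0$ is an open subscheme of the Hilbert scheme.
\end{proof}

\section{Proof of the Main Theorem}

We prove a statement adapted to induction. Let $\cP\to A$ be a torsor under $\Gm^s$ over an abelian variety, and write $k(\cP)=k(A)(z_1,\dots,z_s)$ using a rational trivialization. A valuation is \emph{monomial} if it has the form
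\[\textstyle\sum a_\nu z^\nu\longmapsto\min\{\langle\nu,c\rangle:a_\nu\neq0\},\qquad a_\nu\in k(A),\]
for some $c\in\mathbb Z^s$. A \emph{toric structure} on $X$ is an open embedding $\cP\subset X$ such that all prime divisors in $X\smallsetminus\cP$ are monomial.

For $b\geq1$, we say that $(X,H)$ satisfies $(*_b)$ if:

$\bullet$ $H$ is the pull-back of a hyperplane by an unramified morphism to a projective space;

$\bullet$ there are a connected finite étale cover $X'$ and a free morphism $u:\PP^1\to X'$ of degree at most $b$ such that $H^0(X',\Omega_{X'})\to H^0(\PP^1,u^*\Omega_{X'})$ is surjective.

\noindent This property passes to étale covers, and the condition on $u$ is open.

\begin{theo}\label{ind}
Suppose that $(X,H)$ satisfies $(*_b)$ and $p>b^n$. Let $\cW$ be a finite set of logarithmic valuations. Then some connected finite étale cover of $X$ has a toric structure for which all valuations above $\cW$ are monomial.
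\end{theo}

\begin{proof}
We use induction on $n$. If $\Gamma=0$, Theorem \ref{MS} gives a cover by an abelian variety. Moreover $\cW$ is empty. Indeed, a fixed generator of the canonical bundle on a cover has order $e\geq1$ in $\det\Omega_w(\log)$, and if $w$ were logarithmic we would have $e\geq pe$.

Assume $\Gamma\neq0$. Étale covers of $X$ then have no nonzero $n$-forms, so the morphism $u$ in $(*_b)$ is not constant. Thus $d\leq b$, and Proposition \ref{bundle} applies. The rest of the work is contained in the next lemma, where $\cW$ is replaced on each cover by the set of valuations above it.

\begin{lemm}\label{key}
After a finite étale cover, the following hold.
\begin{enumerate}[label=\alph*.]
\item The group $\Gm$ acts on $X$ and preserves each valuation in $\cW$. There are a smooth projective divisor $Z$ and an invariant open set $X^+\supset Z$ which is a line bundle over $Z$, with zero section $Z$ and the standard action.
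\item Let $\cW^+$ be the union of $\cW$ and the prime divisors in $X\smallsetminus X^+$. There is a Cartier splitting on $Z$ such that the restriction of each $w\in\cW^+$ to $k(Z)=k(X)^{\Gm}$ is trivial, or a multiple of a logarithmic valuation.
\item $(Z,H|_Z)$ satisfies $(*_b)$.
\end{enumerate}
\end{lemm}

Granting this, apply the induction hypothesis to $Z$ and the nontrivial restrictions in $b$. We get an étale cover $Z'$ with a toric structure $\cP_Z\to A$. Since $X$ is birational to $Z\times\PP^1$, the cover $X^+\times_ZZ'$ extends to an étale cover $X'$ of $X$. The map $\operatorname{Pic}A\to\operatorname{Pic}\cP_Z$ is surjective. So the complement of the zero section in $X^+\times_Z\cP_Z$ is a torus torsor $\cP$ over $A$, with one more coordinate $y$.

Let $w$ be a valuation above $\cW$, or a prime divisor in $X'\smallsetminus\cP$. It is invariant under $k^*$ acting on $y$, since a divisible group acts trivially on a finite set. Therefore
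\begin{equation}\label{gauss}
\textstyle w(\sum a_jy^j)=\min_j\,(w(a_j)+j\,w(y)),\qquad a_j\in k(Z').
\end{equation}
By construction, the restriction of $w$ to $k(Z')$ is monomial, possibly trivial. So $w$ is monomial.
\end{proof}

\begin{proof}[Proof of the Main Theorem, (i) and (ii)]
Let $Y$ have a toric structure $\cP\to A$. The projection extends to a morphism $\rho:Y\to A$. An ample divisor $H_Y$ is linearly equivalent to a combination of the boundary divisors and a pull-back from $A$. Locally on $A$, the algebra $\bigoplus_j\rho_*\OO(jH_Y)$ is then spanned by the monomials in the cone over a fixed polytope. So $\rho$ is a toric fibration, and it is the Albanese morphism. Étale covers of $Y$ come from $A$, so passing to a Galois closure over $X$ preserves this description.

In (ii), the very free curve gives $(*_b)$. It lifts to $Y$ and forces $A=0$. Then $\chi(\OO_Y)=1$, so $Y=X$.

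For (i), it remains to obtain $(*_b)$ with $b=b(n,\delta)$ when $p$ is large. Smooth varieties of dimension $n$ and degree $\delta$ are fibres of a family of finite type over $\mathbb Z$. We use Noetherian induction on its base, which we may take integral. If the generic point has positive characteristic, we exclude that prime.

Otherwise, take the maximal rationally connected fibration of the geometric generic fibre \cite[IV.5]{Ko}. Its base has pseudo-effective canonical class \cite{GHS,BDPP}. So we have a smooth proper fibration on a dense open set, whose saturated conormal sheaf $\cN\subset\Omega$ has nonnegative $H$-degree. We also have a morphism $u$, very free in a fibre, or constant if the fibres are points. These data spread out over a generically finite cover of a dense open subset of the base. In particular the degree of $u$ is bounded there.

Let $X$ be an $F$-liftable member of this part of the family. General deformations of $u$ satisfy $H^0(u^*\Omega_X)=\cN_{u(0)}$, so $\cN$ is $\xi$-stable. The divisor of $\det(\xi|_{\cN})$ is effective and has degree at most zero, hence is empty. By purity, the fixed sections of $\cN$ become constant on a finite étale cover. They extend to global forms there, and they span $H^0(u^*\Omega_X)$. This is $(*_b)$.
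\end{proof}

\begin{proof}[Proof of the Corollary]
After shrinking the base, the geometric fibres are smooth and simply connected, of fixed degree. By (i), a dense set of them are toric. Up to equivalence there are finitely many lattice polytopes of given dimension and volume \cite{LZ}. So a dense set of polarized fibres are reductions of a single polarized toric variety. The scheme of polarized isomorphisms with that variety is of finite type, so it dominates the base.
\end{proof}

The proof of Lemma \ref{key} rests on a statement about degenerations of projective space.

\begin{lemm}\label{lin}
Let $O$ be the strict henselization of a divisorial valuation ring over $k$, with uniformizer $s$, residue field $\kappa$ and fraction field $\tilde K$. Let $\xi$ be a Cartier splitting of $\PP^m_{\tilde K}$ relative to $\tilde K$, with $m\geq1$. Let $\OO_w\subset\tilde K(\PP^m)$ be the local ring, at a generic point of the special fibre, of a smooth $O$-scheme birational to $\PP^m_{\tilde K}$. If $\xi$ preserves $\Omega_{\OO_w/O}$, then in suitable coordinates $\OO_w$ is the local ring of $\PP^m_O$ at the generic point of its special fibre.
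\end{lemm}

\begin{proof}
The sheaf of relative exact forms on $\PP^m$ has no $H^1$. So there are exact forms $\gamma_i$ on $(x_i\neq0)$ with $\xi(\dlog(x_i/x_j))=\dlog(x_i/x_j)+\gamma_i-\gamma_j$. Setting $\xi(\dlog x_i)=\dlog x_i+\gamma_i$ extends $\xi$ to the affine cone. In any linear coordinates,
\[\textstyle\xi(\sum\alpha_jdx_j)=\sum J_{ij}(x)\,\alpha_j^p\,dx_i ,\]
where the $J_{ij}$ are homogeneous polynomials of degree $p-1$. For $|I|=p-1$, put $J_I=\partial^IJ$. These matrices are constant, and $J(x)=\sum J_Ix^I/I!$.

Fix a nonzero linear form $\ell$. Extend $w$ to $\tilde K(x_0,\dots,x_m)$ by means of the ring $R=\OO_w[\ell]_{(s)}$, whose residue field $\kappa_R$ is separable over $\kappa$. Put
\[M=\Omega_{R/O}=M_0\oplus R\dlog\ell,\qquad M_0=R\otimes\Omega_{\OO_w/O}.\]
The constant vector fields which preserve $R$ form an $O$-lattice $\mathfrak D$. Choose the coordinates so that $\partial_0,\dots,\partial_m$ is a basis of $\mathfrak D$. Then $M\subset\bigoplus R\,dx_i$, and the image $\bar M$ of $M$ in $\kappa_R^{m+1}$ lies in no hyperplane defined over $\kappa$.

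\smallskip\emph{A constant field $\partial$ which maps $\OO_w$ into $R$ belongs to $\mathfrak D$.} There is a linear form $\ell'$ such that $z=\ell'/\ell$ lies in $\OO_w$ and has residue outside $\kappa$. Otherwise a nonconstant ratio $z$ could be approximated to any order by elements of $\tilde K$, which would give $dz=0$. Now $\partial\ell'-z\,\partial\ell=\ell\,\partial z$ lies in $R$, and $\partial\ell,\partial\ell'\in\tilde K$. This forces $\partial\ell\in O$, so $\partial$ preserves $R$.

\smallskip\emph{The coefficients of $J$ lie in $O$.} If $\alpha\in M_0$, then $\sum_jJ_{ij}\alpha_j^p\in R$. Applying $\partial^I$ gives $\sum_j(J_I)_{ij}\alpha_j^p\in R$. The field $\tilde K$ has a basis $(e_\nu)$ over $\tilde K^p$ consisting of the products of $1,s,\dots,s^{p-1}$ with lifts of a basis of $\kappa$ over $\kappa^p$. Fix $I$ and $i$, and write $(J_I)_{ij}=\sum_\nu e_\nu c_{\nu j}^p$. Then
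\[\textstyle\sum_\nu e_\nu\bigl(\sum_jc_{\nu j}\alpha_j\bigr)^p\in R .\]
Since $s$ is a uniformizer of $R$ and $\kappa_R/\kappa$ is separable, the valuation of this sum is the least valuation of its terms. As $0\leq w(e_\nu)<p$, we get $\sum_jc_{\nu j}\alpha_j\in R$ for all $\alpha\in M_0$. By the previous paragraph $\sum_jc_{\nu j}\partial_j\in\mathfrak D$. So all $c_{\nu j}$ lie in $O$.

\smallskip\emph{Conclusion.} Reorder the coordinates so that $w(x_0)$ is minimal among the $w(x_i)$. Then $M=M_0\oplus R\dlog x_0$, and $dx_i/x_0\in M$ for all $i$. Since
\[\textstyle\xi(\dlog x_0)=\sum_iJ_{i0}(x/x_0)\,dx_i/x_0 ,\]
the module $M$ is $\xi$-stable. It is also stable under the Lie derivatives along the $\partial_i$, which differentiate the coefficients. So it is stable under the maps $\alpha\mapsto J_I\cdot(\alpha_j^p)_j$, and hence under $\alpha\mapsto J(y)\cdot(\alpha_j^p)_j$ for all $y\in O^{m+1}$.

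By \eqref{det}, $\det J$ is nonzero modulo $s$. As $\kappa$ is infinite, we may choose $y$ with $J(y)$ invertible over $O$. Then $\bar M$ is spanned by fixed vectors, which lie in $\kappa^{m+1}$. Thus $\bar M=\kappa_R^{m+1}$, and $M=\bigoplus R\,dx_i$ by Nakayama's lemma.

The Euler field preserves $R$, so $x_i\in R$. The differentials of the residues of the $x_i$ form a basis of $\Omega_{\kappa_R/\kappa}$. These residues are therefore algebraically independent over $\kappa$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
$a.$ Take $\pi:X_0\to T_0$ from Proposition \ref{bundle}. Put $K=k(T_0)$ and $L=k(X)$. Since $\pi_*\Omega_{X_0}=\Omega_{T_0}$, the operator $\xi$ induces a Cartier splitting of $T_0$ and a relative one of $X_0/T_0$. Let $\mathcal V$ be the union of $\cW$ and the prime divisors in $X\smallsetminus X_0$. The latter are components of $\Gamma$.

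\smallskip\emph{A linear model at each $w\in\mathcal V$.} Put $\beta=0$ if $w$ is logarithmic. Otherwise $w$ is a divisor $D$ disjoint from $X_0$, and we put $\beta=\beta_D$. This form is regular on $X_0$, so it is an exact form of $K$. Adjoin a variable $s$, and extend $\xi$ to $K(s)\subset L(s)$ by $\xi(\dlog s)=\dlog s+\beta$.

Let $t$ be a uniformizer of $w$, and define $w'$ on $L(s)$ by $\OO_{w'}=\OO_w[s/t]_{(t)}$. By Lemma \ref{log} and its proof, $\xi(\dlog(s/t))-\dlog(s/t)\in\Omega_w$. So $\xi$ preserves $\Omega_{w'}$, and
\[\ord_{w'}\det\xi=\ord_w\det\xi>0 .\]
The restriction $v$ of $w'$ to $K(s)$ is divisorial by Abhyankar's inequality. The element $s$ is a uniformizer of both $v$ and $w'$.

Let $\cN'$ be the saturation of $\Omega_v\otimes\OO_{w'}$ in $\Omega_{w'}$, and let $c$ be the length of $\cN'/(\Omega_v\otimes\OO_{w'})$. By \eqref{ord} applied to $K(s)$, the determinant of $\xi$ on $\cN'$ has order at most $(p-1)(1-c)$.

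The determinant on $\Omega_{w'}/\cN'$ is a unit. To see this, choose $y_j\in\OO_{w'}$ whose differentials form a basis of this quotient. The dual derivations over $K(s)$ preserve $\OO_{w'}$ and kill $s$. By \eqref{det}, the determinant is not divisible by $s$.

It follows that $c=0$. So $\OO_{w'}$ is a localization of a smooth $\OO_v$-algebra. Let $O$ be the strict henselization of $\OO_v$, with fraction field $\tilde K$. A smooth $O$-scheme with nonempty special fibre has sections. Thus the generic fibre of $\pi$ has a $\tilde K$-point, and it becomes $\PP^m_{\tilde K}$. Lemma \ref{lin} now gives coordinates with the following property:

\begin{quote}
$(\dagger)$ the valuation $w$ is the restriction of the valuation defined by the special fibre of $\PP^m_O$, and the relative Cartier splitting is regular on $\PP^m_O$.
\end{quote}
The regularity holds in codimension one, hence everywhere.

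Note also that if a finite separable extension $K_1/K$ is split by $\tilde K$, then $L\otimes_KK_1$ is unramified at $w$. Indeed, $K_1(s)$ is unramified at $v$, so its base change is unramified at $w'$. This descends along the regular faithfully flat map $\OO_w\to\OO_{w'}$.

\smallskip\emph{A slice and its finite completion.} Let $G=\mathrm{PGL}_{m+1}$. Let $\Sigma\subset H^0(\PP^m,\omega^{1-p})$ be the $G$-stable affine hyperplane of Frobenius splittings, defined by \eqref{det}. The relative determinant of $\xi$ gives an equivariant morphism to $\Sigma$ from the frame bundle $\mathrm{Fr}=\operatorname{Isom}_{T_0}(\PP^m,X_0)$. Let $Y$ be the normalization of the closure of its image. It is an affine $G$-variety, finite over $\Sigma$, and $\mathrm{Fr}$ maps dominantly to it.

For $w\in\mathcal V$, the coordinates in $(\dagger)$ define a $\tilde K$-point of $\mathrm{Fr}$ whose image in $Y$ is an $O$-point. So an invariant function on $Y$ gives a function on $X_0$ with no pole along any divisor of $X$. Thus $k[Y]^G=k$. Invariants of a reductive group separate disjoint closed invariant subsets of an affine variety \cite[App.~1.C]{MFK}. Hence $Y$ has a unique closed orbit. Pick $y_0$ in it, with image $\sigma\in\Sigma$.

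Let $\Delta$ be the identity component of the scheme-theoretic stabilizer of $\sigma$. It contains no subgroup $\alpha_p$. Such a subgroup would give a vector field $\theta\neq0$ with $\theta^p=0$ and $\sigma(\theta\varphi)=0$ for all rational functions $\varphi$. But $\theta\varphi=1$ has a rational solution, and $\sigma(1)=1$.

A connected affine algebraic $k$-group scheme with no subgroup $\alpha_p$ is diagonalizable \cite[IV, \S3, 3.7]{DG}. The preimage of $\Delta$ in $\mathrm{GL}_{m+1}$ is commutative by rigidity, so it is diagonalizable too. We may thus assume that $\Delta$ commutes with the cocharacter $\lambda\mapsto\operatorname{diag}(\lambda,1,\dots,1)$.

Choose a $\Delta$-stable complement $N$ to $T_\sigma(G\sigma)$ in $T_\sigma\Sigma$. The morphism
\[G\times^\Delta N\longrightarrow\Sigma,\qquad[g,\nu]\longmapsto g(\sigma+\nu),\]
is étale at $[1,0]$. Pull it back to $Y$, and let $Y_1$ be the connected component of the étale locus containing $(y_0,[1,0])$. This is an equivariant étale neighbourhood of the closed orbit, with an equivariant map to $G/\Delta$.

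By Zariski's Main Theorem, $Y_1$ is open in the normalization $\bar Y_1$ of $Y$ in $k(Y_1)$. This is an affine $G$-variety, finite over $Y$. Its invariants are integral over $k[Y]^G=k$, so it has a unique closed orbit. The orbit of $(y_0,[1,0])$ is closed in $\bar Y_1$, since it lies over a closed orbit. The closed invariant set $\bar Y_1\smallsetminus Y_1$ therefore contains no closed orbit, and is empty. So $Y_1\to Y$ is finite étale.

\smallskip\emph{The action.} The cover $\mathrm{Fr}\times_YY_1$ descends to a finite étale cover of $T_0$. Let $T_1$ be a connected component of it, and $K_1=k(T_1)$. Over $T_1$, the structure group of $\pi$ reduces to $\Delta$. So the cocharacter above defines an action of $\Gm$ on $X_0\times_{T_0}T_1$, fixing a hyperplane in each fibre.

Let $w\in\mathcal V$. As $O$ is strictly henselian, $Y_1\to Y$ splits over the $O$-point constructed above. Thus $\tilde K$ splits $K_1$, and $LK_1$ is unramified at $w$. The normalization of $X$ in $LK_1$ is therefore étale over $X$.

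Every extension of $w$ to $LK_1$ is induced by the valuation in $(\dagger)$ through some $K$-embedding $K_1\subset\tilde K$. This embedding gives an $O$-point of $Y_1$, hence of $G/\Delta$. So the action extends to $\PP^m_O$, and it preserves the valuation.

Replace $X$ by this étale cover and $X_0$ by its preimage. Now $\Gm$ acts on $X_0$, and it preserves $\cW$ and each prime divisor in $X\smallsetminus X_0$ as valuations. Linearize $\OO(H)|_{X_0}$. Under $\lambda\in k^*$, the order of all sections along a boundary divisor changes by one and the same integer. This defines a homomorphism $k^*\to\mathbb Z$, which must vanish. So $\Gm$ acts on $\bigoplus_jH^0(X,jH)$, and hence on $X$.

The closure $Z$ of the fixed hyperplane bundle is a component of the fixed locus, so it is smooth. After inverting the action if necessary, its normal weight is one. By the theorem of Bia{\l}ynicki-Birula \cite{BB}, the points whose limit as $\lambda\to0$ lies in $Z$ form an open set $X^+$, which is a line bundle over $Z$ with the standard action.

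\smallskip$b.$ The Cartier splittings for which all $w\in\cW$ are logarithmic form a nonempty $\Gm$-stable affine subspace of $\operatorname{Hom}(F^*\Omega_X,\Omega_X)$. It contains the weight zero component of each of its elements. So we may assume that $\xi$ is invariant. The invariant regular $1$-forms on the part of $X^+$ over an open subset of $Z$ are the pull-backs from that subset. Hence $\xi$ induces a Cartier splitting of $Z$.

Let $D$ be a prime divisor in $X\smallsetminus X^+$. By uniqueness, $\beta_D$ is invariant. It is regular on $X^+$, so it comes from $H^0(Z,\cB)=0$. Thus $D$ is logarithmic.

Now let $w\in\cW^+$ have nontrivial restriction to $k(Z)$. This restriction is a multiple of a divisorial valuation $v$. Choose a uniformizer $t$ of $v$, and units $u_i$ lifting a separating transcendence basis of its residue field. Since $w$ is invariant, it has the form \eqref{gauss}, where $y$ is a fibre coordinate on $X^+$. A unimodular monomial change of $(t,y)$ produces a uniformizer of $w$ and a unit whose residue is transcendental over the residue field of $v$ and generates that of $w$. So $\dlog t$, the $\dlog u_i$ and $\dlog y$ form a basis of $\Omega_w(\log)$. Consequently
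\[\Omega_v(\log)=\Omega_{k(Z)}\cap\Omega_w(\log),\]
and this module is $\xi$-stable.

\smallskip$c.$ Let $X'$ and $u$ be as in $(*_b)$. The cover $X'$ corresponds to an étale cover $Z'$ of $Z$, and it is birational to $Z'\times\PP^1$. Let $\rho:X'\dashrightarrow Z'$ be the projection. Its pull-back is an isomorphism on global $1$-forms.

For general $u$, the map $\rho$ is defined along $u$, and $\rho u$ meets the locus where the Cartier splitting of $Z'$ is invertible. So $\rho u$ is free by Lemma \ref{free}. Its image in $Z$ is a component of the limit of the translates $\lambda\cdot u$, so it has degree at most $b$. Finally, a section of $(\rho u)^*\Omega_{Z'}$ pulls back injectively to a section of $u^*\Omega_{X'}$. That section extends to a global form on $X'$, which comes from $Z'$.
\end{proof}

\section{The example of two tangent rulings}

Let $X$ be a smooth projective toric surface whose fan contains the rays through $\pm(1,0)$ and $\pm(1,p)$. Give it the standard lifting, and let $x,y$ be the coordinates of the torus $U$. The characters $y$ and $x^p/y$ define two morphisms $X\to\PP^1$. The general fibres of each are smooth rational curves with trivial normal bundle. Since
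\[\dlog(x^p/y)=-\dlog y,\]
the two rulings determine the same subspace of fixed forms at every point of $U$. Their members through $(1,1)$ are the curves $y=1$ and $y=x^p$, which are distinct and have contact of order $p$.

So fixed forms alone do not distinguish leaves. In this example the two rulings belong to different families, and no harm is done. For small $p$, however, we cannot exclude that two such tangent leaves of a single family are exchanged by monodromy around a logarithmic divisor. The inequality $p>d^n$ rules this out in Proposition \ref{bundle}. Together with the condition $p\nmid d$ in Lemma \ref{leaves}, it is the only use of the size of $p$ in the proof of Theorem \ref{ind}.

\end{document}
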